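\documentclass[twoside,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}

\begin{document}

\title{Surfaces of general type with small $p_g$ and $K^2>5\chi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct simply connected minimal complex surfaces of general type with
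$(p_g,K^2)=(3,24)$ and $(7,56)$, and a minimal surface of general type with
$p_g=1$, $q=0$, $K^2=12$ and $\pi_1=\Z/11\Z$. They are resolutions of
quotients of compact Shimura surfaces. Their fundamental groups are
determined without a computer, by means of Hecke correspondences in
positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Which pairs $(p_g,K^2)$ belong to simply connected minimal surfaces of
general type? Much is known when the invariants are large
\cite{Persson,RoUr}, and far less when $p_g$ is small. H.~Park, J.~Park and
Shin~\cite{PPS} realized $p_g=1$ with $K^2=1,\dots,6,8$ by
$\Q$-Gorenstein smoothing, and Reyes and Urz\'ua~\cite{RU1} obtained every
$K^2\le 9$. These values lie in the range $K^2<5\chi$, where the expected
number of moduli $10\chi-2K^2$ is positive. Outside this range a stable
surface with Wahl singularities always has a nonzero local-to-global
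obstruction space~\cite{RU2}.

The question also asks which small $4$-manifolds have an exotic smooth
structure coming from a complex surface. Symplectic examples with
$K^2\ge5\chi$ are plentiful, but small complex ones are scarce.
Szab\'o~\cite{Szabo2} recently found simply connected surfaces with $p_g=0$
and $K^2=5,6$. Baykur~\cite{Baykur}, and independently Szab\'o, found some
with $(p_g,K^2)=(11,96)$. These constructions depend on computer
calculations.

Another source of surfaces with large $K^2/\chi$ is the theory of quaternion
algebras. Compact Shimura surfaces with small invariants, and their
quotients, were studied by Shavel~\cite{Shavel}, Granath~\cite{Granath},
D\v{z}ambi\'c~\cite{Dzambic}, D\v{z}ambi\'c and Roulleau~\cite{DR1,DR2}, and
Szab\'o~\cite{Szabo1}, who obtains simply connected quotients of fake
quadrics. By Margulis' normal subgroup theorem, the quotient by an involution
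with a fixed point has finite fundamental group. That theorem gives no
information about the order of the group. We determine the group for an
infinite family of such quotients, and the smallest members give the
following result.

\begin{maintheorem}
There are simply connected minimal complex surfaces of general type with
$(p_g,K^2)=(3,24)$ and with $(p_g,K^2)=(7,56)$. There is a minimal complex
surface of general type with $p_g=1$, $q=0$, $K^2=12$ and $\pi_1=\Z/11\Z$.
\end{maintheorem}

The first two surfaces are exotic copies of
$7\CP^2\sharp15\overline{\CP}{}^2$ and $15\CP^2\sharp23\overline{\CP}{}^2$.
The second has $c_1^2>c_2$, and we know of no simply connected surface in
the literature with this property and smaller $p_g$. For $p_g=1$ we fall
short of the natural goal: our surface with $K^2=12$ is not simply
connected, and we do not obtain a simply connected surface with $p_g=1$ and
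$K^2\ge10$.

The construction uses the device of Barlow~\cite{Barlow}: an abelian group of
odd order disappears from $\pi_1$ when one divides by an involution which has
a fixed point and inverts that group. Here the involution is an Atkin--Lehner
involution of a Shimura surface over $\Q(\sqrt5)$, and a local calculation
shows which congruence covers survive in the quotient.

It remains to exclude covers which are not congruence covers. This is a case
of Serre's conjecture on the congruence subgroup property~\cite{Serre}. We
know of no published proof for the algebras which we need, so we give one. We
first extend a finite quotient of the lattice to a much larger group by
transporting \'etale covers along Hecke correspondences modulo $p$. This idea
is due to Ihara~\cite{Ihara} in the case of modular curves; on a surface the
Lefschetz theorem makes it apply to every cover whose group has order prime
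to $p$. We then treat the larger group by adapting the method of Prasad and
Rapinchuk~\cite{PR2}, which is based on approximation in tori.

Section~\ref{sec:construction} describes the construction and gives the
examples with $K^2=24$ and $K^2=12$. Section~\ref{sec:csp} proves the
congruence subgroup property. Section~\ref{sec:examples} contains the example
with $K^2=56$ and some others.

\section{A surface with $p_g=3$, $q=0$, and $K^2=24$}
\label{sec:construction}

Let $F=\Q(\sqrt5)$. This field has narrow class number one and
$\zeta_F(-1)=1/30$. The prime $2$ is inert, and every odd prime has norm at
least $5$. Fix a prime number $\ell\equiv1\pmod5$ and a prime $\fl$ of $F$ of
norm $\ell$. Let $D$ be the quaternion algebra over $F$ ramified exactly at
$2$ and $\fl$. A superscript $1$ denotes elements of reduced norm one.

Let $\nu$ be a totally positive generator of $2\fl$. The field
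$F(\sqrt{-\nu})$ is ramified at $2$ and $\fl$, so it embeds in $D$. Choose
$u\in D$ with $u^2=-\nu$ and a maximal order $O$ containing $u$. For
$v\ne2,\fl$ the element $u$ is a unit of $O_v\cong M_2(O_{F,v})$. For $v=2$
or $\fl$, put $r=4$ or $\ell$, respectively. Then $u$ is a uniformizer of the
unique maximal order $O_v$, and it acts on $O_v/uO_v=\FF_{r^2}$ by
$a\mapsto\bar a=a^r$. In particular $u$ normalizes $O$. Reduction modulo $u$
maps $O_v^1$ onto the group $\mu_{r+1}\subset\FF_{r^2}^*$ of $(r+1)$-th roots
of unity.

For an odd divisor $n$ of $\ell+1$ define
\[
G_\fl=\{g\in O_\fl^1 : (g\bmod u)\in\mu_{2n}\},\qquad
\Gamma_n=O^1\cap G_\fl ,
\]
and put $G_v=O_v^1$ for $v\neq\fl$. The group $\Gamma_n$ is normalized by
$u$. By strong approximation it is dense in $\prod_vG_v$ and has index
$(\ell+1)/2n$ in $O^1$.

\begin{lemma}\label{lem:torsion}
The only elements of finite order in $\Gamma_n$ are $\pm1$.
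\end{lemma}

\begin{proof}
Any other such element is a root of unity of degree $2$ over $F$, so it has a
power of order $3$, $4$ or $5$. Reduction modulo $u$ preserves orders which
are prime to the residue characteristic. At $2$ the reduction lies in
$\mu_5$, which excludes order $3$. At $\fl$ it lies in $\mu_{2n}$, which
excludes orders $4$ and $5$ because $n$ is odd and $5\nmid\ell+1$.
\end{proof}

Through the two real places, $\Gamma_n$ is a cocompact irreducible lattice in
$\SL_2(\R)^2$. Let $\HH$ be the upper half plane. By Lemma~\ref{lem:torsion},
$W_n=\Gamma_n\backslash\HH^2$ is a smooth projective surface with ample
canonical class. It has $q=0$, $K^2=2e$ and $\chi=e/4$, and its Euler number
$e$ is given by Shimizu's volume formula (see \cite{Shavel,Dzambic}):
\begin{equation}\label{eq:volume}
e(W_n)=2\zeta_F(-1)(4-1)(\ell-1)\cdot\frac{\ell+1}{2n}
      =\frac{\ell^2-1}{10n}.
\end{equation}

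Since $\nrd u=\nu$ is totally positive and is not a square, $u$ induces a
nontrivial holomorphic involution of $W_n$. An element of order two in
$D^*/F^*$ acts nontrivially on both factors of $\HH^2$. So the fixed points
of $u$ on $W_n$ are isolated, and they give nodes of $W_n/u$. Let $t$ be
their number, and let $X(\ell,n)$ be the minimal resolution of $W_n/u$.

\begin{proposition}\label{prop:invariants}
The surface $X(\ell,n)$ is minimal of general type, with
\[
K^2=\frac{\ell^2-1}{10n},\qquad \chi=\frac{K^2+t}{8}.
\]
The number $t$ does not depend on $n$. If $m$ is the largest odd divisor of
$\ell+1$, then $0<t\le e(W_m)$ and $t\equiv e(W_m)\pmod8$.
\end{proposition}

\begin{proof}
The surface $W_n/u$ has only nodes and its canonical class is ample. Hence
$X(\ell,n)$ is minimal of general type, and $K^2=K_{W_n}^2/2=e(W_n)$. Its
Euler number is $(e(W_n)-t)/2+2t$, so Noether's formula gives $\chi$.

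The map $W_n\to W_m$ is an \'etale Galois cover with cyclic group
$\mu_{2m}/\mu_{2n}$ of odd order, and $u$ inverts this group. Therefore $u$
has exactly one fixed point over each of its fixed points on $W_m$. So $t$ is
independent of $n$. It is positive because $u$ is elliptic in both factors.
Finally, the holomorphic Lefschetz formula gives $t/4=1+\tau$, where $\tau$
is the trace of $u$ on $H^2(W_m,\mathcal O)$. We have $\tau\le p_g(W_m)$ and
$\tau\equiv p_g(W_m)\pmod 2$. Since $1+p_g(W_m)=e(W_m)/4$, the last
assertions follow.
\end{proof}

Let $M_v$ be the closed normal subgroup of $G_v$ generated by the commutators
$[u,g]=ugu^{-1}g^{-1}$ with $g\in G_v$.

\begin{lemma}\label{lem:local}
We have $M_v=G_v$ for $v\neq\fl$. The group $G_\fl/M_\fl$ is $\{\pm1\}$ if
$n>1$, and $\{\pm1\}\times\Z/\ell\Z$ if $n=1$.
\end{lemma}

\begin{proof}
Let $v\ne2,\fl$, with residue field $k_v$. Modulo $v$ the matrix $u$ is
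invertible of trace zero, hence not scalar. So the image of $M_v$ in
$\SL_2(k_v)$ is normal and not central. It is the whole group since
$|k_v|\ge5$. The successive quotients of the congruence filtration are
isomorphic to $\mathfrak{sl}_2(k_v)$, which has no nonzero coinvariants under
$\SL_2(k_v)$. Taking commutators with elements of $M_v$, we see that $M_v$
covers each of these quotients. Thus $M_v=G_v$.

Now let $v=2$ or $\fl$, and let $U_i$ be the group of $g\in O_v^1$ with
$g\equiv1\pmod{u^i}$. The map $1+au^i\mapsto (a \bmod u)$ embeds
$U_i/U_{i+1}$ in $\FF_{r^2}$; we call $a$ the leading coefficient. For even
$i$, the norm condition forces $a+\bar a=0$. Direct calculation gives the
following rules.
\begin{enumerate}
\item[(a)] For odd $i$, conjugation by an element with residue
$\zeta\in\mu_{r+1}$ multiplies the leading coefficient by
$\zeta^{1-r}=\zeta^2$.
\item[(b)] The commutator of $1+au$ and $1+bu^{i}$ has coefficient
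$a\bar b-\bar ab$ at $u^{i+1}$ if $i$ is odd, and $a(\bar b-b)$ if $i$ is
even.
\item[(c)] The commutator $[u,1+au^i]$ has coefficient $\bar a-a$ at $u^i$.
\end{enumerate}
Commutators have norm one. So (a) and (b) show that $U_i/U_{i+1}$ is all of
$\FF_{r^2}$ for odd $i$, and is the space of elements of trace zero for even
$i$.

Let $H$ be the group of residues of $G_v$. Since $u$ inverts $H$, the
residues of $M_v$ are the squares in $H$. They form $\mu_5$ for $v=2$ and
$\mu_n$ for $v=\fl$. Suppose that $v=2$ or $n>1$. Then $M_v$ has an element
whose residue satisfies $\zeta^2\ne1$. By (a), $M_v$ covers $U_i/U_{i+1}$ for
odd $i$, and then by (b) for even $i$. Hence $U_1\subset M_v$, which proves
the claim in these cases.

Suppose that $v=\fl$ and $n=1$, so $G_\fl=\{\pm1\}\times U_1$. As $\ell$ is
odd, $M_\fl$ covers $U_i/U_{i+1}$ for even $i$ by (c), and then for odd
$i\ge3$ by (b). So $U_2\subset M_\fl$. By (c), $M_\fl/U_2$ is the space of
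elements of trace zero in $U_1/U_2=\FF_{\ell^2}$, which has index $\ell$.
\end{proof}

\begin{proposition}\label{prop:pi1}
The surface $X(\ell,n)$ is simply connected if $n>1$, and
$\pi_1(X(\ell,1))=\Z/\ell\Z$. In particular $q=0$.
\end{proposition}

\begin{proof}
Put $\Gamma^+=(\Gamma_n/\{\pm1\})\rtimes\langle u\rangle\subset D^*/F^*$, so
that $W_n/u=\Gamma^+\backslash\HH^2$. Resolving nodes does not change the
fundamental group. By Armstrong's theorem~\cite{Armstrong}, this group is the
quotient of $\Gamma^+$ by the subgroup generated by the elements with a fixed
point. These elements are involutions by Lemma~\ref{lem:torsion}, and $u$ is
one of them.

The quotient of $\Gamma^+$ by the normal closure of $u$ is $\Gamma_n/M$,
where $M$ is the normal subgroup generated by $-1$ and all $[u,\gamma]$ with
$\gamma\in\Gamma_n$. The closure of $M$ in $\prod G_v$ is
$\{\pm1\}\prod M_v$. In particular $M$ is not central, so it has finite index
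by the normal subgroup theorem~\cite[Chapter~IV]{Margulis}. By
Theorem~\ref{thm:csp} below, $M$ is a congruence subgroup. Therefore
\[
\Gamma_n/M=\prod G_v\Big/\{\pm1\}\prod M_v .
\]
By Lemma~\ref{lem:local} this group is trivial for $n>1$ and is $\Z/\ell\Z$
for $n=1$. Its order is odd, so every involution of $\Gamma^+$ is already
trivial in it. Hence it is the fundamental group.
\end{proof}

\subsection*{Main construction}

Take $\ell=41$. Then $m=21$, and $e(W_{21})=8$ by \eqref{eq:volume}.
Proposition~\ref{prop:invariants} forces $t=8$. So $X(41,7)$ has $K^2=24$ and
$\chi=4$. By Proposition~\ref{prop:pi1} it is simply connected, and thus
$p_g=3$.

\begin{remark}
The signature of $X(41,n)$ is $K^2-8\chi=-8$. For $n>1$ its intersection form
is therefore odd, by Rokhlin's theorem. By Freedman's theorem the surface is
homeomorphic to $(2p_g+1)\CP^2\sharp(2p_g+9)\overline{\CP}{}^2$. It is not
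diffeomorphic to this manifold, whose Seiberg--Witten invariants vanish.
\end{remark}

\subsection{An example with $p_g=1$, $K^2=12$, and $\pi_1=\Z/11\Z$}

Take $\ell=11$. Then $m=3$ and $e(W_3)=4$, so $t=4$. The surface $X(11,1)$
has $K^2=12$ and $\chi=2$, and its fundamental group is $\Z/11\Z$. Hence
$q=0$ and $p_g=1$.

\section{The congruence subgroup property}\label{sec:csp}

In this section $F$ is any real quadratic field, $D$ is a quaternion division
algebra over $F$ which is split at both real places, and $O$ is a maximal
order.

\begin{theorem}\label{thm:csp}
Every subgroup of finite index in $O^1$ contains a principal congruence
subgroup.
\end{theorem}

We begin by recalling the results which we use. Let $R$ be the product of the
compact groups $D_v^1$ over the primes $v$ at which $D$ is ramified.

\begin{proposition}[Margulis~\cite{Margulis2}; see
{\cite[Chapter~9]{PlRa}}]\label{prop:MP}
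Every non-central normal subgroup of $D^1$ is the inverse image of an open
normal subgroup of $R$.
\end{proposition}

\begin{proposition}[Prasad and Rapinchuk~{\cite[Main Theorem]{PR1}}]
\label{prop:meta}
A topological central extension of the group $D^1(\mathbb A_f)$ of finite
adelic points by $\R/\Z$ is trivial if it splits over $D^1$.
\end{proposition}

This is the vanishing of the metaplectic kernel for the set of real places.
It holds because $\SL_2(\R)$ is not simply connected.

\begin{proposition}[Grothendieck~{\cite[Expos\'es IX, X]{SGA1}}]
\label{prop:SGA}
Let $k=\overline{\FF}_p$, let $\mathbb W$ be its ring of Witt vectors, and fix
an embedding $\mathbb W\subset\C$. Let $\mathcal Y$ be proper over
$\mathbb W$, and let $\Phi$ be a finite group.
\begin{enumerate}
\item Restriction is an equivalence between $\Phi$-torsors on $\mathcal Y$
and $\Phi$-torsors on $\mathcal Y_k$.
\item If $\mathcal Y$ is smooth over $\mathbb W$ and $p\nmid|\Phi|$, then
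every $\Phi$-torsor on $\mathcal Y_\C$ comes from $\mathcal Y$.
\end{enumerate}
\end{proposition}

Put $\Gamma(O)=\{\gamma\in O^1:\gamma\equiv1\pmod{3O}\}$. For a set $P$ of
prime numbers, let $O[1/P]$ be obtained from $O$ by inverting all of them.
Theorem~\ref{thm:csp} follows at once from the next two propositions.

\begin{proposition}\label{prop:extend}
Let $\varphi:\Gamma(O)\to\Phi$ be a homomorphism to a finite group. Let $P$
be the set of primes $p>\max(3,|\Phi|)$ which are inert in $F$ and unramified
in $D$. Then $\varphi$ extends to
$\{\gamma\in O[1/P]^1:\gamma\equiv1\pmod 3\}$.
\end{proposition}

\begin{proposition}\label{prop:large}
Let $P$ be a set of primes inert in $F$ and unramified in $D$, containing all
but finitely many such primes. Then every subgroup of finite index in
$O[1/P]^1$ contains a principal congruence subgroup.
\end{proposition}

\subsection{Extending a finite quotient}

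The geometric part of the proof is a descent lemma.

\begin{lemma}\label{lem:descent}
Let $S$ be a smooth connected projective surface over an algebraically closed
field, and let $N\subset S$ be the zero set of a section of an ample line
bundle. Let $\pi:Z\to S$ be proper and put $Z_N=\pi^{-1}(N)$. Assume that
\begin{enumerate}
\item the fibers over closed points of $N$ are connected and simply
connected;
\item $Z=Z_1\cup Z_2\cup Z_N$, where each $Z_i$ is closed and maps
bijectively onto $S$, and $Z_1\cap Z_2\subset Z_N$.
\end{enumerate}
Then every torsor $T$ on $Z$ under a finite group $\Phi$ is pulled back from
$S$.
\end{lemma}

\begin{proof}
By (1) and proper base change, the direct image of $T|_{Z_N}$ is a
$\Phi$-torsor $T_N$ on $N$, and $T|_{Z_N}=\pi^*T_N$. This suffices if $N=S$,
so assume that $N$ is the support of an ample divisor.

The maps $Z_i\to S$ are finite and bijective, hence universal homeomorphisms.
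So $T|_{Z_i}=\pi^*T_i$ for torsors $T_i$ on $S$. Restricting to
$Z_i\cap Z_N$ gives isomorphisms $\theta_i:T_i|_N\to T_N$.

The inverse image of $N$ in any connected finite \'etale cover of $S$
supports an ample divisor, and so it is connected. Thus
$\pi_1(N)\to\pi_1(S)$ is onto, and $\theta_2^{-1}\theta_1$ extends to an
isomorphism $T_1\to T_2$. We now have isomorphisms between $T$ and
$\pi^*T_1$ on each of $Z_1$, $Z_2$ and $Z_N$. All overlaps lie in $Z_N$, and
there the isomorphisms agree by construction. Morphisms of \'etale covers
glue along finite closed coverings \cite[Expos\'e IX]{SGA1}, so
$T\cong\pi^*T_1$.
\end{proof}

Let $p\ge5$ be inert in $F$ and unramified in $D$. A maximal order $O'$ is a
\emph{$p$-neighbor} of $O$ if it agrees with $O$ away from $p$ and $O'_p$ is
adjacent to $O_p$ in the tree of $\SL_2(F_p)$.

\begin{lemma}\label{lem:edge}
Let $O'$ be a $p$-neighbor of $O$, and let $\Phi$ be a finite group of order
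prime to $p$. For every homomorphism $\varphi':\Gamma(O')\to\Phi$ there is a
homomorphism $\varphi:\Gamma(O)\to\Phi$ which agrees with $\varphi'$ on
$\Gamma(O)\cap\Gamma(O')$.
\end{lemma}

\begin{proof}
Choose $\delta\in O$ of trace zero which is a unit at $p$ and has totally
negative square. Then $x^*=\delta^{-1}\bar x\delta$ is a positive involution
of $D$, where the bar is quaternion conjugation. On the left $D$-module $D$
take the alternating form
$\operatorname{Tr}_{F/\Q}\trd(\delta x\bar y)$, for which $O_p$ is self-dual.
This is a PEL datum of type C, unramified at $p$, with group
$\{g\in D^*:\nrd g\in\Q^*\}$.

Let $\mathcal S$ be the moduli scheme of this datum over $\mathbb W$, with
principal level $3$. It parametrizes abelian fourfolds $A$ with a prime-to-$p$
polarization, a level structure, and an action of $O\otimes\Z_{(p)}$
satisfying the determinant condition. It is smooth, and it is projective
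because $D$ is a division algebra. Its complex fiber is the Shimura variety
of the datum \cite[\S\S5, 8]{Kottwitz}.

Let $\pi:\mathcal Z\to\mathcal S$ be the projective scheme parametrizing the
isotropic $O$-stable finite flat subgroups $H\subset A[p]$ of order $p^4$. We
describe the fiber of $\pi$ over a $k$-point $A$; compare \cite{Stamm} for
Hilbert modular surfaces. Apply a $*$-invariant idempotent of rank one in
$O_p=M_2(O_{F,p})$ to the Dieudonn\'e module of $A[p]$. The result is a sum
$M_0\oplus M_1$ of two planes, the eigenspaces of $O_F/p$, and the
polarization induces an alternating form on each. Since $p$ is inert,
Frobenius $\mathsf F$ and Verschiebung $\mathsf V$ interchange the planes. By
the determinant condition they have rank one on each plane. Let
$f_i,v_i\subset M_i$ be the images of $\mathsf F$ and $\mathsf V$. They are
also the kernels of $\mathsf V$ and $\mathsf F$, respectively.

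The subgroups $H$ correspond to the two-dimensional subspaces $L_0\oplus L_1$
which are stable under $\mathsf F$ and $\mathsf V$. Each $L_i$ must be a
line, because $\mathsf F\ne0$ on $M_i$, so isotropy is automatic. Stability
is equivalent to
\begin{equation}\label{eq:stable}
(L_0=v_0\text{ or }L_1=f_1)\quad\text{and}\quad
(L_0=f_0\text{ or }L_1=v_1).
\end{equation}
The variety $A$ is ordinary exactly when $f_i\ne v_i$ for both $i$. In that
case the only solutions of \eqref{eq:stable} are $(f_0,f_1)$ and $(v_0,v_1)$.
Otherwise the solutions form either one ruling of
$\mathbb P(M_0)\times\mathbb P(M_1)$, or two rulings meeting in a point. The
pair $(L_0,L_1)$ is read off from the image of
$H^1_{dR}(A/H)\to H^1_{dR}(A)$, which has constant rank. So it defines a
morphism from the reduced fiber onto the set of solutions. This morphism is
proper and bijective, hence a universal homeomorphism. Thus the fibers over
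non-ordinary points are connected and simply connected.

Let $Z_1,Z_2\subset\mathcal Z_k$ be the images of $\mathcal S_k$ under
$A\mapsto(A,\ker\mathsf F)$ and $A\mapsto(A^{(p)},\ker\mathsf V)$. They are
closed and map bijectively onto $\mathcal S_k$. Over an ordinary point they
give the two distinct points of the fiber. The non-ordinary locus is the zero
set of the Hasse invariant. This is a section of a positive power of the
determinant of the Hodge bundle, which is ample because $\mathcal S_k$ is
finite over a moduli space of polarized abelian varieties
\cite[Chapter~IX]{MB}. So Lemma~\ref{lem:descent} applies to $\pi$ over each
component of $\mathcal S_k$.

Since both $L_i$ are lines, $A/H$ again satisfies the determinant condition.
This is a condition on ranks, so it holds on all of $\mathcal Z$. Hence
$(A,H)\mapsto A/H$ defines a second morphism $\rho:\mathcal Z\to\mathcal S$.
Over $\C$ we obtain the usual Hecke correspondence. It has a component on
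which $\pi$ and $\rho$ are the natural maps
\[
\Gamma(O)\backslash\HH^2\ \longleftarrow\
(\Gamma(O)\cap\Gamma(O'))\backslash\HH^2\ \longrightarrow\
\Gamma(O')\backslash\HH^2
\]
onto components of $\mathcal S_\C$.

Now $\varphi'$ defines a $\Phi$-torsor on the component on the right. Extend
it trivially to the other components, and then to a torsor $T'$ on
$\mathcal S$ by Proposition~\ref{prop:SGA}(2). By Lemma~\ref{lem:descent},
the restriction of $\rho^*T'$ to $\mathcal Z_k$ is pulled back by $\pi$ from
$\mathcal S_k$. Applying Proposition~\ref{prop:SGA}(1) to $\mathcal S$ and to
$\mathcal Z$, we get a torsor $T$ on $\mathcal S$ with
$\pi^*T\cong\rho^*T'$. The monodromy of $T$ on $\Gamma(O)\backslash\HH^2$,
conjugated by a suitable element of $\Phi$, is the required $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
Choose a $p$-neighbor of $O$ for each $p\in P$. For a finite set
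$I\subset P$, let $O_I$ be the maximal order which agrees with the chosen
neighbor at each $p\in I$ and with $O$ elsewhere. Put
$\Gamma_I=\Gamma(O_I)$. Call a homomorphism $\Gamma_I\to\Phi$
\emph{admissible} if it agrees with $\varphi$ on a principal congruence
subgroup $\Delta\subset\Gamma_I$ of level $3c$, where all prime factors of $c$
lie in $P$.

There is at most one admissible homomorphism. Indeed, two of them give a map
$\Gamma_I\to\Phi\times\Phi$ which sends some such $\Delta$ into the diagonal.
By strong approximation $\Gamma_I/\Delta=\SL_2(O_F/c)$. This group is
generated by elementary matrices, whose orders are prime to $|\Phi|$. So
$\Gamma_I$ and $\Delta$ have the same image.

By Lemma~\ref{lem:edge} and induction, an admissible $\varphi_I$ exists for
every $I$. By the same lemma and uniqueness, $\varphi_I$ and $\varphi_J$
agree on $\Gamma_I\cap\Gamma_J$ when $I$ and $J$ differ by one element. The
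same then holds for all $I$ and $J$, since
$\Gamma_I\cap\Gamma_J\subset\Gamma_{I'}$ whenever
$I\cap J\subset I'\subset I\cup J$.

For a finite set $\Sigma\subset P$, the group of
$\gamma\in O[1/\Sigma]^1$ with $\gamma\equiv1\pmod3$ acts on the product of
the trees of $\SL_2(F_p)$, $p\in\Sigma$. By strong approximation, the cube
with vertices $O_I$ for $I\subset\Sigma$ is a strict fundamental domain. The
stabilizers of its faces are the $\Gamma_I$ and their intersections. A
product of trees is simply connected, so the group is the direct limit of
these stabilizers \cite[II.12.21]{BH}. Hence the $\varphi_I$ have a unique
common extension to it. We conclude by taking the union over all $\Sigma$.
\end{proof}

\subsection{Inverting almost all inert primes}

Let $P$ be as in Proposition~\ref{prop:large}. We also regard it as a set of
primes of $F$.

\begin{lemma}\label{lem:torus}
Let $L$ be a quadratic extension of $F$ which is not Galois over $\Q$. Let
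$\mathbb V$ be the product of the local unit groups of $L$ at the finite
primes not over $P$, and let $\mathbb U\subset\mathbb V$ be the kernel of the
norm to $F$. Then the closure of $L^*\cap\mathbb U$ contains the eighth power
of every element of $\mathbb U$.
\end{lemma}

\begin{proof}
Let $\eta$ be a continuous character of $\mathbb U$ which is trivial on
$L^*\cap\mathbb U$. We must show that $\eta^8=1$. Let $\sigma$ generate
$\Gal(L/F)$, and put $\psi(x)=\eta(x/\sigma x)$ for $x\in\mathbb V$. This
character is trivial on $L^*\cap\mathbb V$. Since the class group is finite,
it extends to an id\`ele class character of finite order which is trivial at
all places over $P$ and $\infty$. We view the extension as a character $\psi$
of $\Gal(\overline\Q/L)$. It is unramified at each prime over $P$ and trivial
on its Frobenius element.

The Galois closure $\tilde L$ of $L$ over $\Q$ has dihedral group of order
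$8$. This group has two involutions $s,s'$ which act nontrivially on $F$.
Their product is central and induces $\sigma$ on $L$.

Let $g\in\Gal(\overline\Q/\Q)$ map to $s$ or $s'$. By Chebotarev's theorem,
on any given finite Galois extension $g$ is a Frobenius element at some
$p\in P$. Then $g^2$ is a Frobenius element at a prime of $L$ over $p$, so
$\psi(g^2)=1$. For $h\in\Gal(\overline\Q/\tilde L)$ the same applies to $hg$,
and therefore
\[
1=\psi((hg)^2)=\psi(h)\,\psi(ghg^{-1}).
\]
So $s$ and $s'$ both invert the restriction of $\psi$ to
$\Gal(\overline\Q/\tilde L)$, and their product fixes it. Thus
$\psi/\psi^\sigma$ is trivial on this subgroup of index two, and
$(\psi/\psi^\sigma)^2=1$. On $\mathbb V$ we have $\psi^\sigma=\psi^{-1}$, so
$\psi^4=1$ there. On $\mathbb U$ we have $\psi=\eta^2$. Hence $\eta^8=1$.
\end{proof}

Put $\Lambda=O[1/P]^1$. Let $\widehat\Lambda$ be its profinite completion,
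and let $\overline\Lambda=\prod_{v\notin P}O_v^1$ be its congruence
completion. Proposition~\ref{prop:large} says that the kernel $C$ of
$\widehat\Lambda\to\overline\Lambda$ is trivial.

\begin{lemma}\label{lem:centralizer}
For $x\in C$ and $y\in\overline\Lambda$, some lift of $y^8$ to
$\widehat\Lambda$ commutes with $x$.
\end{lemma}

\begin{proof}
Let $U$ be an open normal subgroup of $\widehat\Lambda$, with image
$\overline U$ in $\overline\Lambda$. By compactness it is enough to find, for
each $U$, an element $z\in\Lambda$ with $[z,x]\in U$ and
$z\in y^8\overline U$.

The group $\overline U$ contains a product of open normal subgroups
$U_v\subset O_v^1$, with $U_v=O_v^1$ for $v$ outside a finite set $\Sigma$.
For $v\in\Sigma$ choose a regular semisimple element $y_v'\in y_vU_v$. Let
$\Omega_v$ be the set of regular semisimple elements of $U_v$ which commute
with a $U_v$-conjugate of $y'_v$. It is open and nonempty. Choose also two
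distinct conjugate primes $v_1,v_2\notin\Sigma$ at which $D$ is split. Let
$\Omega_{v_1}\subset O^1_{v_1}$ and $\Omega_{v_2}\subset O^1_{v_2}$ be the
open sets of regular semisimple elements which are split and non-split,
respectively.

The coset $xU$ maps onto $\overline U$, and $\Lambda$ is dense in
$\widehat\Lambda$. So there is $\gamma\in\Lambda\cap xU$ lying in all these
sets $\Omega_v$. The field $L=F(\gamma)$ is not Galois over $\Q$, since $v_1$
splits in it and $v_2$ does not. By the choice of $\gamma$, the group
$\mathbb U$ of Lemma~\ref{lem:torus} contains an element of $y\overline U$.
That lemma then gives $z\in L\cap\Lambda$ in the open set $y^8\overline U$.
The element $z$ commutes with $\gamma$, and hence with $x$ modulo $U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
The group $D^1$ commensurates $\Lambda$. Let $\widehat G$ be its completion
for the topology defined by the subgroups of finite index in $\Lambda$. By
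strong approximation there is an exact sequence
\[
1\to C\to\widehat G\to R\times G'\to1,
\]
where $G'$ is the restricted product of the groups $\SL_2(F_v)$ over the
primes $v\notin P$ at which $D$ is split.

The elements of $\widehat G$ which preserve every conjugacy class of $C$ form
a closed normal subgroup $\widehat G_0\supset C$. By
Lemma~\ref{lem:centralizer} its image contains all eighth powers in
$\overline\Lambda$. So the image contains each $\SL_2(F_v)$ in $G'$, and also
an open subgroup of $R$. Thus $\widehat G_0$ has finite index. It normalizes
every open normal subgroup of $C$, so each of these contains one which is
open in $C$ and normal in $\widehat G$.

Suppose that $C\ne1$. Dividing by a maximal proper subgroup of this kind, we
get an extension
\[
1\to B\to E\to R\times G'\to1,
\]
where $B\neq1$ is a finite minimal normal subgroup and $D^1$ is dense in $E$.
By Proposition~\ref{prop:MP} and density,
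\begin{itemize}
\item[$(*)$] every continuous homomorphism from $E$ to a profinite group or
to $\R/\Z$ factors through $R$, and in particular is trivial on $B$.
\end{itemize}
Apply this to $E\to\operatorname{Aut}(B)$. It shows that the inverse image
$E'$ of $G'$ centralizes $B$. In particular $B$ is abelian.

Assume first that $B$ is central in $E$, and choose a nontrivial character of
$B$. The pull-back of $E$ to $D^1(\mathbb A_f)$ is the product of $E$ with the
restricted product of the groups $\SL_2(F_p)$, $p\in P$, and it splits over
$D^1$. By Proposition~\ref{prop:meta} the character extends continuously to
this pull-back, hence to $E$. This contradicts $(*)$.

Otherwise, by minimality, $B$ contains no nontrivial central element of $E$.
Let $E''$ be the closure of $[E',E']$. It maps onto $G'$, because $G'$ is
topologically perfect and $B$ is finite. If $g\in E$ lies over $R$, then
$h\mapsto[g,h]$ is a continuous homomorphism from $E'$ to the abelian group
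$B$, so $g$ centralizes $E''$. Hence $E''\cap B$ is central in $E$, and so it
is trivial. Now $E/E''$ is an extension of $R$ by $B$. It is a profinite
group into which $B$ injects, which again contradicts $(*)$. Therefore $C=1$.
\end{proof}

\section{Further simply connected surfaces}\label{sec:examples}

Each example below follows from Propositions~\ref{prop:invariants} and
\ref{prop:pi1}, so we only list the data.

\subsection{An example with $p_g=7$ and $K^2=56$}

Take $\ell=41$ and $n=3$. As in the main construction, $t=8$. The surface
$X(41,3)$ is simply connected, with $K^2=56$, $\chi=8$ and $c_2=40$. This
completes the proof of the theorem stated in the introduction.

\subsection{Examples with $p_g\le1$}

The surface $X(41,21)$ is simply connected with $p_g=1$ and $K^2=8$, as is
the last example in \cite{PPS}. The surface $X(11,3)$ is simply connected
with $p_g=0$ and $K^2=4$.

\subsection{An infinite family}

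Let $\ell\equiv41\pmod{60}$. Then $m=(\ell+1)/2$ is divisible by $3$, and
$e(W_m)=(\ell-1)/5$. So $X(\ell,3)$ is simply connected, with
\[
K^2=\frac{\ell^2-1}{30},\qquad 0<8\chi-K^2\le\frac{\ell-1}{5}.
\]
In particular $K^2/\chi$ tends to $8$ as $\ell$ grows.

\end{document}
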